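# A disproof of Erdős's conjecture on Sidon subsets, via sharp bounds in random sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős conjectured that every set of $N$ integers contains a Sidon subset of size $(1-o(1))\sqrt N$. We disprove this: there are $N$-element sets whose Sidon subsets all have at most $(0.6382+o(1))\sqrt N$ elements. This follows from an asymptotic formula for the largest Sidon subset of a $p$-random subset of $\{1,\dots,n\}$, valid for $p\ge n^{-1/3+\delta}$, where the exponent $1/3$ is best possible. We also double the best known lower bound in Erdős's problem. Finally, we determine the number of Sidon sets of size $s$ up to a factor $e^{o(s)}$ when $n^{1/3+\delta}\le s=o(\sqrt n)$.

## 1. Introduction

A set $S$ is *Sidon* if $a+b=c+d$ with $a,b,c,d\in S$ implies $\{a,b\}=\{c,d\}$. Write $\operatorname{sid}(A)$ for the size of the largest Sidon subset of $A$, and let $[n]=\{1,\dots,n\}$. By results of Erdős and Turán [5] and Singer [11], $\operatorname{sid}([n])=(1+o(1))\sqrt n$. All logarithms are natural.

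### Erdős's conjecture

Let
$$H(N)=\min\{\operatorname{sid}(A): A\subset\mathbb Z,\ |A|=N\}.$$
Allowing sets of reals gives the same function [3]. Erdős conjectured that intervals are asymptotically the worst case, that is, $H(N)\sim\sqrt N$; see [3] and [4, Problem 530]. Alon and Erdős [2] suggested the stronger statement that every $N$-element set is a union of $(1+o(1))\sqrt N$ Sidon sets.

Komlós, Sulyok and Szemerédi [8] proved that $H(N)\ge(c-o(1))\sqrt N$ for some $c>0$. Abbott [1] obtained $c=2/25$, and Bailleul and Riblet [3] recently obtained $c=1/(3\sqrt3)$. To my knowledge, the best upper bound was the bound $(1+o(1))\sqrt N$ given by intervals.

Put
$$c_*=\max_{\lambda>0}\frac{1-e^{-\lambda}}{\sqrt\lambda}=0.63817\ldots$$

**Theorem 1.** *As $N\to\infty$,*
$$\Big(\frac{2}{3\sqrt3}-o(1)\Big)\sqrt N\le H(N)\le(c_*+o(1))\sqrt N .$$

So Erdős's conjecture is false. The Alon–Erdős statement is false too, since for large $N$ some $N$-element sets cannot be covered by $1.56\sqrt N$ Sidon sets. We do not determine whether $H(N)/\sqrt N$ converges.

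### Random sets

Let $[n]_p$ contain each element of $[n]$ independently with probability $p$. Kohayakawa, Lee, Rödl and Samotij [7] proved that, with high probability, $\operatorname{sid}([n]_p)=\Theta(\sqrt{pn})$ for $p\ge n^{-1/3}(\log n)^{8/3}$. We determine the asymptotics. Define
$$\gamma(p)=\max_{k\in\mathbb N}\frac{1-(1-p)^k}{\sqrt k}.$$

**Theorem 2.** *For every $\varepsilon>0$ there is $K$ such that, if $n^{-1/3}(\log n)^K\le p\le1$, then with probability $1-o(1)$,*
$$\big|\operatorname{sid}([n]_p)-\gamma(p)\sqrt n\big|\le\varepsilon\sqrt{pn}.$$

In particular, $\operatorname{sid}([n]_p)=(c_*+o(1))\sqrt{pn}$ with high probability when $n^{-1/3+\delta}\le p=o(1)$. The case $p=1/2$ shows that almost every $A\subseteq[n]$ has $\operatorname{sid}(A)=(3/4+o(1))\sqrt{|A|}$. The exponent $1/3$ is optimal, because $\operatorname{sid}([n]_p)=n^{1/3+o(1)}$ with high probability throughout $n^{-2/3}\le p\le n^{-1/3}$ [7].

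### Sidon sets of a given size

In the range of the next theorem, the number of Sidon $s$-subsets of $[n]$ was known to be $(\Theta(n/s^2))^s$ [7]. We find the constant. Let $\alpha=0.7968\ldots$ be the positive root of $1-\alpha=e^{-2\alpha}$, and let $\beta=e^2\alpha(1-\alpha)=1.1963\ldots$

**Theorem 3.** *Fix $\delta>0$. If $n^{1/3+\delta}\le s=o(\sqrt n)$, then the number of Sidon $s$-subsets of $[n]$ is $\big((\beta+o(1))\,n/s^2\big)^s$.*

### The structure theorem

All three upper bounds come from one statement. Given $n$, $s$ and $\varepsilon$, a *template* consists of pairwise disjoint sets $W,B_1,\dots,B_r\subseteq[n]$ with
$$|W|\le\varepsilon n/s\qquad\text{and}\qquad\sum_i\sqrt{|B_i|}\le(1+\varepsilon)\sqrt n .$$
The sets $B_i$ are its *blocks*. The *score* of a set $A$ on the template is
$$|A\cap W|+|\{i:A\cap B_i\neq\emptyset\}|.$$

**Theorem 4.** *For every $\varepsilon\in(0,1/2)$ there is $K$ such that the following holds for all large $n$ and all integers $s$ with $n^{1/3}(\log n)^K\le s\le2\sqrt n$. There is a family of at most $e^{s/\log n}$ templates such that every Sidon $s$-subset of $[n]$ has score at least $(1-\varepsilon)s$ on one of them.*

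### Method and credit

We follow the approach that Nenadov [9] used to count arcs in $\mathbb F_q^2$, which goes back to [6, 7]. One fixes a small subset of the unknown set, encodes the constraints involving that subset as a graph, and applies graph containers in place of hypergraph containers. We iterate this step with fresh subsets.

Yang [12] recently proved that $[n]$ has $5^{(1/2+o(1))\sqrt n}$ Sidon subsets, matching a construction of Saxton and Thomason [10]. That proof sets aside quadruples with a popular sum or difference, cuts each container into parts, and gives a part of size $k$ the weight $\sqrt k$ in an Erdős–Turán argument. Our proof shares these three ideas.

Yang works at the scale $s\asymp\sqrt n$, with hypergraph containers and parts of size at most $(\log n)^{1/3}$. That approach could presumably also give Theorem 2 for constant $p$. In Theorem 4 the natural block size $n/s^2$ can be almost $n^{1/3}$, and we construct both the containers and the blocks differently.

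Apart from standard inequalities, we use only Singer's theorem and the prime number theorem.

## 2. Tools

The first lemma is the Kleitman–Winston algorithm [6]. The set $I$ need not be independent.

**Lemma 5.** *Let $G$ be a graph on $V\subseteq[n]$, let $\Delta>0$, and let $I\subseteq V$. There are sets $T\subseteq I$ and $V'\subseteq V$ such that:*

- *$|T|\le|V|/\Delta$, and $V'$ is determined by $G$, $\Delta$ and $T$;*
- *all degrees in $G[V']$ are less than $\Delta$;*
- *every element of $I\setminus V'$ lies in $T$ or has a neighbour in $T$.*

*Proof.* Start with $V'=V$ and $T=\emptyset$. While $G[V']$ has a vertex of degree at least $\Delta$, take the least such vertex $v$. If $v\in I$, add $v$ to $T$ and delete $v$ and its neighbours from $V'$. Otherwise delete only $v$. Each addition to $T$ deletes more than $\Delta$ vertices. Running the procedure with $T$ in place of $I$ produces the same $V'$. ∎

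For $F\subseteq[n]$, let $G_F$ be the graph on $[n]$ in which distinct $x,y$ are adjacent if $x-y\in F-F$.

**Lemma 6.** *Let $S\subseteq[n]$ be Sidon, and let $F\subseteq S$ have size $f\ge1$.*

*(a) Every edge of $G_F$ with both ends in $S$ has both ends in $F$.*

*(b) There are $O(\log n)$ sets $T_i\subseteq S$, each of size at most $8n/f^2$, and a set $C\subseteq[n]$ determined by $F$ and the sequence $(T_i)$, such that $|C|\le8n/f$ and $S\subseteq C\cup F\cup\bigcup_iT_i$.*

*Proof.* Part (a) holds because a nonzero difference has at most one representation in $S$.

For (b), let $U\subseteq[n]$. By Cauchy–Schwarz, the equation $a+y=b+x$ has at least $f^2|U|^2/(2n)$ solutions with $a,b\in F$ and $x,y\in U$. Exactly $f|U|$ of them have $a=b$. The others correspond bijectively to the ordered edges of $G_F[U]$. Hence, if $|U|\ge4n/f$, then $G_F[U]$ has average degree at least $f^2|U|/(4n)$.

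Start with $C=[n]$. While $|C|>8n/f$, apply Lemma 5 to $G_F[C]$ with $I=S\cap C$ and $\Delta=f^2|C|/(8n)$, and replace $C$ by $V'$. The average degree bound forces $|V'|<|C|/2$, so there are $O(\log n)$ steps. In each step $|T|\le8n/f^2$, and by (a) the elements of $S$ that are removed lie in $T\cup F$. ∎

An *isometry* is a map $x\mapsto\pm x+t$ of $\mathbb Z$. Two distinct isometries agree in at most one point.

**Lemma 7.** *Let $S$ be Sidon.*

*(a) For each isometry $g$, at most two elements $y\in S$ satisfy $gy\in S\setminus\{y\}$. Also $|gS\cap g'S|\le2$ for distinct isometries $g,g'$.*

*(b) If $m>0$, $|U|\le m$ and $t\ge2\sqrt m$, then at most $2m/t$ isometries $g$ satisfy $|gS\cap U|\ge t$.*

*Proof.* In $S$, a nonzero difference has at most one representation and a sum has at most two ordered representations. So a non-identity isometry maps at most two elements of $S$ into $S$. This gives (a).

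For (b), suppose there are $r=\lfloor2m/t\rfloor+1$ such isometries. Then $r-1\le t/2$, and inclusion–exclusion gives $|U|\ge rt-2\binom r2\ge rt/2>m$, a contradiction. ∎

## 3. Containers

**Conventions for Sections 3–5.** Fix $\varepsilon$, let $s$ be as in Theorem 4, and put
$$L=\log n,\qquad h=\frac n{s^2}\ge\frac14,\qquad\kappa=\frac hL,\qquad m=8L^4hs .$$
We have $s/h=s^3/n\ge L^{3K}$. The constant $K$ is chosen last, so we may freely use
$$hL^c=o(s)\tag{1}$$
for each of the finitely many constants $c=c(\varepsilon)$ that arise. All asymptotic estimates are uniform in $s$ and in the Sidon set considered.

Fewer than $4n$ isometries map some point of $[n]$ into $[n]$. A *palette* is a set of such isometries that contains the identity and is closed under inverses. By (1), there are at most $e^{s/L^2}$ palettes of size at most $hL^c$. For a palette $\Phi$, write $\Phi x=\{gx:g\in\Phi\}$.

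Given a palette $\Phi_0$, call a quadruple $(a,b,x,y)$ *free* if $a-b=x-y\ne0$ and no $g\in\Phi_0$ maps $\{a,b\}$ onto $\{x,y\}$. Then $(a,b,x,y)$ is free if and only if $(b,a,y,x)$ is.

For $U\subseteq[n]$, let $\Gamma(U)$ be the graph on $U$ in which $a$ and $b$ are adjacent if more than $\kappa$ pairs $(x,y)\in U^2$ make $(a,b,x,y)$ free. It depends only on $U$ and $\Phi_0$.

**Proposition 8.** *There is a family of at most $e^{O(s/L^2)}$ pairs $(C,\Phi_0)$, with $C\subseteq[n]$ and $\Phi_0$ a palette, such that:*

*(i) for each pair, $|C|\le m$, $|\Phi_0|\le hL^{29}$, and all degrees in $\Gamma(C)$ are less than $hs/L^7$;*

*(ii) every Sidon $s$-set $S\subseteq[n]$ satisfies $|S\setminus C|=O(s/L^2)$ for some pair.*

*Proof.* Put $\rho=L^{-4}$ and $\eta=L^{-24}$. Given $S$, we construct sets $C_0\supseteq C_1\supseteq C$ in three stages.

**Stage 1: a coarse container.** Apply Lemma 6(b) to any $F\subseteq S$ of size $\lceil\rho s\rceil$. This gives a set $C_0$ with $|C_0|\le m$. Each $T_i$ has size at most $8L^8h\le\rho s$, so $|S\setminus C_0|=O(L\rho s)$.

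Let $\Phi_0$ consist of the identity, all isometries $g$ with $|gS\cap C_0|\ge\eta s$, and their inverses. By (1), Lemma 7(b) applies and gives
$$|\Phi_0|\le1+\frac{4m}{\eta s}\le hL^{29}.$$

**Stage 2: few free quadruples with $a,b\in S$.** For $A\subseteq S$ and $U\subseteq C_0$, let $Q(A,U)$ be the number of free quadruples in $A^2\times U^2$. Put
$$Q_0=10^4\eta sm/\rho=8\cdot10^4\,hs^2/L^{16}.$$

*Claim. Suppose that $U\subseteq C_0$ and $Q:=Q(S,U)\ge Q_0$. Then there are $F,T\subseteq S$, each of size at most $4\rho s$, and a set $U'\subseteq U$ determined by $U,F,T$, such that*
$$S\cap(U\setminus U')\subseteq F\cup T\qquad\text{and}\qquad Q(S,U')\le0.7\,Q.$$

For $x\in U$, let $d_A(x)$ be the number of free quadruples in $A^2\times U^2$ with third coordinate $x$. Fix $x$, and regard the pairs $(a,b)$ counted by $d_S(x)$ as the arcs of a loopless digraph on $S$. Each arc determines $y=x-a+b$.

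If $a$ has an out-neighbour, then the translation $u\mapsto u+x-a$ is not in $\Phi_0$. This translation maps every out-neighbour of $a$ into $C_0$, so $a$ has fewer than $\eta s$ out-neighbours. The same argument with the reflection $u\mapsto x+b-u$ shows that each $b$ has fewer than $\eta s$ in-neighbours.

Let $F$ contain each element of $S$ independently with probability $\rho$. Then $\mathbb E\,d_F(x)=\rho^2d_S(x)$. Vertex-disjoint arcs survive independently, and each arc shares exactly one vertex with at most $4\eta s$ arcs. Since $\rho\eta s\ge1$,
$$\operatorname{Var}d_F(x)\le(2\rho^2+4\eta s\rho^3)\,d_S(x)\le6\eta s\rho^3d_S(x).$$
By Cauchy–Schwarz and $Q\ge Q_0$,
$$\mathbb E\sum_{x\in U}\big|\rho^{-2}d_F(x)-d_S(x)\big|\le\sum_{x\in U}\sqrt{6\eta s\,d_S(x)/\rho}\le\sqrt{6\eta smQ/\rho}\le\frac Q{40}.$$
By two applications of Markov's inequality, we can fix $F$ with $|F|\le4\rho s$ and
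$$\sum_{x\in U}\big|\rho^{-2}d_F(x)-d_S(x)\big|\le0.1\,Q.\tag{2}$$

Apply Lemma 5 to $G_F[U]$ with $I=S\cap U$ and $\Delta=\rho^2Q_0/(10m)=10^3\rho\eta s$, obtaining $T$ and $U'$. Then $|T|\le m/\Delta\le hL^{32}\le\rho s$, and $S\cap(U\setminus U')\subseteq F\cup T$ by Lemma 6(a).

Since $F$ is Sidon, $Q(F,U')$ is at most the number of ordered edges of $G_F[U']$. Thus $Q(F,U')\le m\Delta\le0.1\rho^2Q$. By (2) and the symmetry of free quadruples,
$$0.9\rho^2Q\le Q(F,U)\le Q(F,U')+2\sum_{x\in U\setminus U'}d_F(x).$$
Hence $\sum_{x\in U\setminus U'}d_F(x)\ge0.4\rho^2Q$, and (2) gives $\sum_{x\in U\setminus U'}d_S(x)\ge0.3\,Q$. This proves the claim.

As $Q(S,C_0)\le n^3$ and $Q_0\ge1$, after $O(L)$ applications of the claim we reach a set $C_1\subseteq C_0$ with $Q(S,C_1)<Q_0$ and $|S\setminus C_1|=O(L\rho s)$.

**Stage 3: from $S$ to the container.** The degrees in the subgraph of $\Gamma(C_1)$ induced by $S\cap C_1$ sum to at most $Q_0/\kappa=O(s^2/L^{15})$. Let $I$ be the set of vertices whose degree in this subgraph is at most $s/L^{13}$. Then $|(S\cap C_1)\setminus I|=O(s/L^2)$.

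Apply Lemma 5 to $\Gamma(C_1)$ and $I$ with $\Delta=hs/L^7$, obtaining $T$ and $C=V'$. Then $|T|\le m/\Delta=8L^{11}$, so
$$|I\setminus C|\le|T|\,(1+s/L^{13})=O(s/L^2).$$
This gives (ii). Since $\Gamma(C)$ is a subgraph of $\Gamma(C_1)[C]$, we also have (i).

Finally, $(C,\Phi_0)$ is determined by $\Phi_0$ and the lists of sets $F$ and $T$ used in the three stages. These are $O(L)$ subsets of $[n]$, each of size at most $4\rho s$. So the number of possible pairs is at most $e^{s/L^2}e^{O(L^2\rho s)}=e^{O(s/L^2)}$. ∎

## 4. A weighted Erdős–Turán inequality

**Lemma 9.** *Let $(C,\Phi_0)$ be a pair from Proposition 8. For every palette $\Phi\supseteq\Phi_0$ and every $X\subseteq C$,*
$$\sum_{x\in X}\frac1{\sqrt{|\Phi x\cap X|+\kappa}}\le(1+o(1))\sqrt n .$$

*Proof.* It suffices to treat $\Phi=\Phi_0$. Write $w(x)$ for the summand.

Call an integer *singular* if two distinct members of $\Phi_0$ agree on it. There are at most $|\Phi_0|^2\le hs/L^7$ singular integers, by (1). Call $(a,b)\in X^2$ *bad* if $a=b$, or $ab$ is an edge of $\Gamma(C)$, or one of $a,b$ is singular. Call it *good* otherwise.

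There are $O(mhs/L^7)=O(hn/L^3)$ bad pairs, and $w(a)w(b)\le1/\kappa=L/h$ for every pair. Hence
$$\sum_{(a,b)\text{ bad}}w(a)w(b)=O(n/L^2).\tag{3}$$

Let $r(d)$ be the number of pairs $(x,y)\in X^2$ with $x-y=d$. Suppose that $(a,b)$ is good and $a-b=d$. At most $\kappa$ of these $r(d)$ pairs make $(a,b,x,y)$ free. For each of the others, choose $g\in\Phi_0$ mapping $\{a,b\}$ onto $\{x,y\}$.

As $d\ne0$, different pairs $(x,y)$ are different as sets, so they receive different isometries $g$. As $a$ is not singular, the points $ga\in X$ are then distinct. Therefore $r(d)\le|\Phi_0a\cap X|+\kappa=w(a)^{-2}$. The same holds for $b$, so $w(a)w(b)\le1/r(d)$. It follows that, for every $d$,
$$\sum_{(a,b)\text{ good},\ a-b=d}w(a)w(b)\le1.\tag{4}$$

Put $\ell=\lceil n/L\rceil$. Fewer than $n+\ell$ intervals $P$ of $\ell$ consecutive integers meet $[n]$, and each point of $X$ lies in $\ell$ of them. By Cauchy–Schwarz,
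$$\frac{\ell^2}{n+\ell}\Big(\sum_{x\in X}w(x)\Big)^2\le\sum_P\Big(\sum_{x\in X\cap P}w(x)\Big)^2=\sum_{a,b\in X}(\ell-|a-b|)_+\,w(a)w(b).$$
Since $\sum_d(\ell-|d|)_+=\ell^2$, (3) and (4) bound the right side by $\ell^2+O(\ell n/L^2)=(1+o(1))\ell^2$. The lemma follows. ∎

## 5. Proof of Theorem 4

Put
$$\delta=\varepsilon^2/25,\qquad J=\lceil\delta^{-4}\rceil,\qquad D=\lceil h/\delta^2\rceil\le2h/\delta^2 .$$
Let $S\subseteq[n]$ be a Sidon $s$-set, and fix a pair $(C,\Phi_0)$ for it from Proposition 8.

We first enlarge $\Phi_0$ to a palette $\Phi$ for which the relation $z\in\Phi x$ on $C$ is almost transitive near $S$. We then round this relation to disjoint blocks.

### Step 1: a chain of palettes

Let $c_0=29$ and $c_{j+1}=2c_j+6$. For $0\le j<J$, put $t_j=s/L^{2c_j+1}$. Obtain $\Phi_{j+1}$ from $\Phi_j$ by adding all isometries $g$ with $|gS\cap C|\ge t_j$, together with their inverses.

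By (1) and Lemma 7(b), at most $4m/t_j=32hL^{2c_j+5}$ isometries are added. So $|\Phi_j|\le hL^{c_j}$ for all $j\le J$. By (1), the number $M=|\Phi_J|$ satisfies
$$M^2=o(hs)\qquad\text{and}\qquad M^3=o(h^2s).\tag{5}$$

For $x\in C$, put $\Lambda_j(x)=\Phi_jx\cap C$ and $k_j(x)=|\Lambda_j(x)|$. These sets increase with $j$ and contain $x$. Also $z\in\Lambda_j(x)$ if and only if $x\in\Lambda_j(z)$. For $j<J$, define
$$e_j(y)=\sum_{z\in\Lambda_j(y)}|\Lambda_j(z)\setminus\Lambda_{j+1}(y)|.$$

A pair $(z,x)$ counted by $e_j(y)$ has the form $z=gy$, $x=g'gy\in C$, where $g,g'\in\Phi_j$ and $g'g\notin\Phi_{j+1}$. For each such $(g,g')$, fewer than $t_j$ elements $y\in S$ satisfy $g'gy\in C$. Hence
$$\sum_{y\in S\cap C}e_j(y)\le|\Phi_j|^2t_j\le h^2s/L.\tag{6}$$

We need two more counts. In both, $y$ and $y'$ range over distinct elements of $S\cap C$.

**(A)** There are at most $2M^2$ triples $(y,y',x)$ with $x\in\Lambda_J(y)\cap\Lambda_J(y')$.

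**(B)** There are at most $2M^3$ quadruples $(y,y',x,x')$ with $x\in\Lambda_J(y)$, $x'\in\Lambda_J(x)$ and $y'\in\Lambda_J(x')$.

To see this, fix the two (respectively three) members of $\Phi_J$ that lead from $y$ to $y'$. Their composition maps $y$ into $S\setminus\{y\}$. By Lemma 7(a) there are at most two choices of $y$, and $y$ determines the other points.

### Step 2: few points of $S$ have large neighbourhoods

Let $S'=\{y\in S\cap C:k_J(y)\ge D\}$. We claim that
$$|S'|\le2\delta s.\tag{7}$$

Suppose not. For each $y\in S'$ choose $X_y\subseteq\Lambda_J(y)$ of size $D$, and let $X=\bigcup_{y\in S'}X_y$. By (A) and (5), $|X|=(1-o(1))|S'|D$. By (B) and (5),
$$\sum_{x\in X}|\Phi_Jx\cap X|\le|S'|D^2+2M^3=(1+o(1))|X|D.$$
The function $u\mapsto(u+\kappa)^{-1/2}$ is convex and decreasing, and $\kappa=o(D)$. So the sum in Lemma 9, for $X$ and $\Phi_J$, is at least
$$(1-o(1))\frac{|X|}{\sqrt D}=(1-o(1))|S'|\sqrt D\ge(2-o(1))\,s\sqrt h=(2-o(1))\sqrt n .$$
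This contradicts Lemma 9 and proves (7).

### Step 3: choosing the palette

Let $S_1=(S\cap C)\setminus S'$. Since $k_J<D$ on $S_1$, telescoping gives some $j<J$ with
$$\sum_{y\in S_1}\big(k_{j+1}(y)-k_j(y)\big)\le sD/J\le2\delta^2hs.\tag{8}$$

Fix this $j$, and write $\Phi=\Phi_j$, $\Lambda=\Lambda_j$ and $k=k_j$. Call $(C,\Phi)$ the *label* of $S$. There are at most $e^{O(s/L^2)}$ labels, and the label determines $\Lambda$ and $k$.

### Step 4: random blocks

The following construction depends only on the label. Let $W=\{x\in C:k(x)<\delta h\}$. Lemma 9 with $X=C$ gives
$$|W|\le(1+o(1))\sqrt{n(\delta h+\kappa)}=(\sqrt\delta+o(1))\,n/s\le\varepsilon n/s.$$

We form blocks using a random ordering, as in the usual proof of the Caro–Wei bound. Give each $x\in C$ an exponential random variable of rate $1$, and give an extra symbol $*$ one of rate $\kappa$, all independent. For $x\in C$, let $\pi(x)$ be the member of $\Lambda(x)\cup\{*\}$ whose variable is smallest.

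Call $z\in C$ a *centre* if $\pi(z)=z$. This has probability $1/(k(z)+\kappa)$. For each centre $z$, define the block
$$B_z=\{x\in C\setminus W:\pi(x)=z\}\subseteq\Lambda(z).$$
The blocks are pairwise disjoint and avoid $W$. Put $Z=\sum_{z\text{ centre}}\sqrt{|B_z|}$. By Lemma 9,
$$\mathbb EZ\le\sum_{z\in C}\frac{\sqrt{k(z)}}{k(z)+\kappa}\le(1+o(1))\sqrt n.\tag{9}$$

### Step 5: the score of $S$

Let $y\in S_1\setminus W$, so that $k(y)\ge\delta h$. For $z\in\Lambda(y)$, let $E_{y,z}$ be the event that $\pi(y)=\pi(z)=z$. For fixed $y$ these events are disjoint, and their union is the event that $y$ lies in a block.

We have $|\Lambda(y)\cup\Lambda(z)|\le k_{j+1}(y)+|\Lambda(z)\setminus\Lambda_{j+1}(y)|$. Using $1/(k+u)\ge1/k-u/k^2$, we get
$$\Pr(E_{y,z})=\frac1{|\Lambda(y)\cup\Lambda(z)|+\kappa}\ge\frac1{k(y)}-\frac{k_{j+1}(y)-k(y)+\kappa+|\Lambda(z)\setminus\Lambda_{j+1}(y)|}{k(y)^2}.$$
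Summing over $z\in\Lambda(y)$ gives
$$\Pr(y\text{ lies in no block})\le\frac{k_{j+1}(y)-k(y)+\kappa}{\delta h}+\frac{e_j(y)}{\delta^2h^2}.$$
By (6) and (8), the expected number of $y\in S_1\setminus W$ lying in no block is at most $2\delta s+o(s)$.

Now suppose that $y\in S_1\setminus W$ shares a block with another element $y'\in S$. Then $E_{y,z}$ holds for some $z\in\Lambda(y)\cap\Lambda(y')$. By (A) there are at most $2M^2$ such pairs $(y,z)$, and each has $\Pr(E_{y,z})\le1/(\delta h)$. By (5), the expected number of such $y$ is $o(s)$.

Let $Y\ge0$ be $s$ minus the score of $S$ on $W$ and the blocks. Each element of $S\cap W$ contributes one to the score, as does each element that is the only member of $S$ in its block. Combining the last two estimates with (7) and $|S\setminus C|=o(s)$, we obtain
$$\mathbb EY\le4\delta s+o(s)\le5\delta s.$$

By Markov's inequality and (9),
$$\Pr(Y>\varepsilon s)\le\frac\varepsilon5,\qquad\Pr\big(Z>(1+\varepsilon)\sqrt n\big)\le\frac{1+o(1)}{1+\varepsilon}\le1-\frac\varepsilon2.$$
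So with probability at least $\varepsilon/4$, the construction yields a template on which $S$ has score at least $(1-\varepsilon)s$.

### Step 6: one family for all $S$

For each label, run the construction $n^2$ times independently, and keep the outcomes that are templates. A given $S$ has no suitable template with probability at most $(1-\varepsilon/4)^{n^2}<2^{-n}$. Hence some choice of outcomes serves every Sidon $s$-set. The resulting family has at most $n^2e^{O(s/L^2)}\le e^{s/L}$ members. ∎

## 6. Proofs of Theorems 1–3

Singer's theorem [11] gives, for each prime $q$, a Sidon set of size $q+1$ in $\mathbb Z/(q^2+q+1)\mathbb Z$. We use the standard lifting of such sets; compare [7, 10].

**Lemma 10.** *If $k=k(n)\in\mathbb N$ and $n/k\to\infty$, then $[n]$ contains $(1+o(1))\sqrt{n/k}$ disjoint blocks of size $k$ such that every set formed by choosing at most one element from each block is Sidon.*

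*Proof.* By the prime number theorem there is a prime $q=(1+o(1))\sqrt{n/k}$ with $v=q^2+q+1\le n/k$. For each residue in a Singer set modulo $v$, take its $k$ representatives in $[kv]$ as a block. ∎

We also need three facts about $\gamma$.

First, using $1-(1-p)^k\le\min(1,pk)\le\sqrt{pk}$ for the upper bound and $k=\lceil1/p\rceil$ for the lower bound, we have
$$0.4\sqrt p\le\gamma(p)\le\sqrt p.\tag{10}$$

Second, a maximising $k$ satisfies $k\le\gamma(p)^{-2}\le7/p$.

Third, $\gamma(p)/\sqrt p\to c_*$ as $p\to0$. This follows on writing $(1-p)^k=e^{-p'k}$, where $p'=-\log(1-p)\sim p$.

### Proof of Theorem 2

We may assume $\varepsilon<1/2$. Put $\mu=\gamma(p)\sqrt n$, so that $\mu\to\infty$ and $\mu\le\sqrt{pn}$.

*Lower bound.* Apply Lemma 10 with a maximising $k$. The number of blocks met by $[n]_p$ is binomial with mean $(1+o(1))\mu$. So $\operatorname{sid}([n]_p)\ge(1-\varepsilon)\mu$ with probability $1-o(1)$.

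*Upper bound.* Let $s=\lceil(1+\varepsilon)\mu\rceil$, and apply Theorem 4 with $\varepsilon'=\varepsilon/40$ in place of $\varepsilon$. By (10), $s$ lies in the required range if the constant $K$ in Theorem 2 is large enough.

Fix a template. Its sets are disjoint, so the score $X$ of $[n]_p$ is a sum of independent indicator variables. By the definition of $\gamma$ and (10),
$$\mathbb EX\le p|W|+\gamma(p)\sum_i\sqrt{|B_i|}\le\frac{\varepsilon'pn}s+(1+\varepsilon')\mu\le(1+8\varepsilon')\mu=(1+0.2\varepsilon)\mu.$$

If $[n]_p$ contains a Sidon $s$-set, then on some template
$$X\ge(1-\varepsilon')s\ge(1+0.9\varepsilon)\mu.$$
By Chernoff's inequality and a union bound, this has probability at most $e^{s/\log n}e^{-\Omega(\varepsilon^2\mu)}=o(1)$. ∎

### Proof of Theorem 1

*Upper bound.* Fix $p,\varepsilon\in(0,1)$ and let $n=\lceil(1+\varepsilon)N/p\rceil$. With probability $1-o(1)$, the set $[n]_p$ has at least $N$ elements and satisfies the conclusion of Theorem 2. Taking any $N$ of its elements gives
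$$\limsup_{N\to\infty}\frac{H(N)}{\sqrt N}\le\Big(\frac{\gamma(p)}{\sqrt p}+\varepsilon\Big)\sqrt{1+\varepsilon}.$$
Now let $\varepsilon\to0$ and $p\to0$.

*Lower bound.* We refine the argument of [3] by adding a random shift, which makes the images of the points pairwise independent.

Let $A\subset\mathbb Z$ have $N$ elements. Choose a prime $q$ with $v=q^2+q+1=(3/4+o(1))N$, and a Singer set $\Sigma$ modulo $v$. For $\sigma\in\Sigma$, let
$$I_\sigma=\Big[\frac\sigma v,\frac{\sigma+1/2}v\Big)\subset\mathbb R/\mathbb Z.$$
Take independent uniform $\xi,\zeta\in\mathbb R/\mathbb Z$ and put $\phi(a)=a\xi+\zeta$. The points $\phi(a)$, $a\in A$, are uniform and pairwise independent.

Put $\lambda=N/(2v)=2/3+o(1)$. By inclusion–exclusion, each $I_\sigma$ meets $\phi(A)$ with probability at least $\lambda-\lambda^2/2$. So for some $\xi,\zeta$, the number of intervals met is at least
$$(q+1)\Big(\lambda-\frac{\lambda^2}2\Big)=\Big(\frac2{3\sqrt3}+o(1)\Big)\sqrt N.$$

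For each interval $I_\sigma$ that is met, select one $a\in A$ with $\phi(a)\in I_\sigma$, and write $\sigma_a=\sigma$. Suppose that selected elements satisfy $a+b=c+d$. Then $\phi(a)+\phi(b)=\phi(c)+\phi(d)$, so the integer $\sigma_a+\sigma_b-\sigma_c-\sigma_d$ is at distance less than $1$ from a multiple of $v$. It is therefore a multiple of $v$.

Since $\Sigma$ is Sidon, $\{\sigma_a,\sigma_b\}=\{\sigma_c,\sigma_d\}$, and hence $\{a,b\}=\{c,d\}$. So the selected elements form a Sidon set. ∎

### Proof of Theorem 3

Here $h=n/s^2\to\infty$.

*Lower bound.* Lemma 10 with $k=\lceil\alpha^2h\rceil$ gives $r=(1+o(1))s/\alpha$ blocks. The number of Sidon $s$-sets is therefore at least
$$\binom rsk^s=\Big((1+o(1))\,\alpha(1-\alpha)^{-(1-\alpha)/\alpha}\,h\Big)^s=\big((\beta+o(1))h\big)^s,$$
where the last step uses $1-\alpha=e^{-2\alpha}$.

*Upper bound.* Let $\theta=\max_{x>0}\log(1+x)/\sqrt x$. The maximiser satisfies $\log(1+x)=2x/(1+x)$, so $x/(1+x)=\alpha$. Hence $\theta^2=4\alpha(1-\alpha)$ and $\beta=e^2\theta^2/4$.

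Fix $\varepsilon\in(0,1/2)$ and put $t=\lceil(1-\varepsilon)s\rceil$. By Theorem 4, every Sidon $s$-set $S$ has a $t$-subset $F$ that, for one of $e^{o(s)}$ templates, lies in $W\cup\bigcup_iB_i$ and meets each block at most once. With $\lambda=4/(\theta^2h)$, the number of such sets $F$ for one template is at most
$$\lambda^{-t}(1+\lambda)^{|W|}\prod_i(1+\lambda|B_i|)\le\lambda^{-t}\exp\Big(\frac{\lambda\varepsilon n}s+(1+\varepsilon)\theta\sqrt{\lambda n}\Big)=(\beta h)^te^{O(\varepsilon s)}.$$

Given $F$, apply Lemma 6(b). There are $e^{O(h\log^2n)}=e^{o(s)}$ choices for the sequence $(T_i)$. Each choice confines $S\setminus F$ to the set $C\cup\bigcup_iT_i$, which has at most $17hs$ elements. So the number of ways to extend $F$ to $S$ is at most
$$e^{o(s)}\Big(\frac{17ehs}{s-t}\Big)^{s-t}=h^{s-t}e^{O(\varepsilon\log(1/\varepsilon))s}.$$

The total number of Sidon $s$-sets is thus at most $(\beta h)^se^{O(\varepsilon\log(1/\varepsilon))s}$ for large $n$. Letting $\varepsilon\to0$ completes the proof. ∎
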